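\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Mean-field limit in bounded domains]{The mean-field limit for Coulomb particles in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We derive the Vlasov-Poisson system with specular reflection in a bounded convex domain from Newton's equations for $N$ charges, on arbitrary time intervals. In the plane the Coulomb force has no cutoff, and any $o(N)$ particles are asymptotically independent. In three dimensions the force is cut off at distance $N^{-\beta}$, $\beta<1/3$.
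\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the derivation from particle dynamics of the Vlasov-Poisson system in a smooth bounded domain $\Omega\subset\R^d$ with a reflecting wall:
\begin{align}
&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\quad f(0)=f_0, && (x,v)\in D:=\Omega\times\R^d,\label{V}\\
&E=\nabla\phi,\quad \Delta\phi=\rho:=\int f\,dv,\quad \partial_n\phi|_{\partial\Omega}=h,\label{P}\\
&f(t,x,v)=f(t,x,v^*),\quad v^*:=v-2(n\cdot v)n, && x\in\partial\Omega.\label{S}
\end{align}
Here $n$ is the outer normal, $f_0$ is a probability density, and $h$ is smooth and positive with $\int_{\partial\Omega}h=1$.

Let $G$ be the symmetric Neumann function of $\Omega$, so that $\Delta G(\cdot,y)$ is the unit mass at $y$ minus $|\Omega|^{-1}$. Let $\phi_0$ solve (\ref{P}) with $\rho=|\Omega|^{-1}$. With $K=\nabla_xG$ and $E_0=\nabla\phi_0$, equation (\ref{P}) becomes
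\begin{equation}
E(t,x)=E_0(x)+\int_\Omega K(x,y)\rho(t,y)\,dy.\label{field}
\end{equation}
It is classical that $G$ is bounded above, is smooth off the diagonal, and satisfies (cf. \cite{Kr})
\begin{equation}
|K(x,y)|\le C|x-y|^{1-d},\qquad|\nabla_{x,y}K(x,y)|\le C|x-y|^{-d},\qquad x,y\in\bar\Omega.\label{green}
\end{equation}

In the microscopic model each of $N$ charges moves in the field that (\ref{P}) assigns to the other $N-1$:
\begin{equation}
\dot X_i=V_i,\qquad \dot V_i=E_0(X_i)+\frac1{N-1}\sum_{j\ne i}K(X_i,X_j),\qquad V_i\mapsto V_i^*\ \text{ at }\partial\Omega.\label{N}
\end{equation}
In particular a charge does not feel its own image. We write $Z_i=(X_i,V_i)$ and $Z=(Z_1,\dots,Z_N)$. The $Z_i(0)$ are always independent with law $f_0$. The mean-field problem is to show that the $Z_i(t)$ become independent with law $f(t)$ as $N\to\infty$.

In the absence of walls this problem has a long history. Smooth forces were treated in \cite{BH}, \cite{Do}, singularities $|x|^{-\alpha}$ with $\alpha<1$ in \cite{HJ}, bounded forces in \cite{JW}, and square integrable forces in \cite{BDJ}. Duerinckx and Jabin \cite{DJ} recently reached the planar Coulomb force without cutoff. Stronger singularities are allowed in \cite{NN} in the presence of a vanishing noise, and the limit of the likelihood ratio is identified for singular forces in \cite{ALF}. For the Coulomb force in $\R^3$, the limit holds on arbitrary time intervals with a cutoff $N^{-\beta}$, where $\beta<1/3$ in \cite{LP} and $\beta<5/12$ in \cite{FP}. He and Lin \cite{HL} have removed the cutoff for short times.

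A wall makes the problem different even for smooth forces. The flow is not Lipschitz near the grazing set
\[
\Gamma=\{(x,v):x\in\partial\Omega,\ n\cdot v=0\},
\]
so the stability estimate of \cite{Do} does not apply. The classical theory of (\ref{V})-(\ref{S}) relies on velocity lemmas, which keep the characteristics away from $\Gamma$. It was developed in \cite{Guo} for a half space and in \cite{Hw}, \cite{HV}, \cite{CI} for convex domains. These lemmas need a modulus of continuity for the field, and the field of point charges has none. Mean-field limits with specular reflection have been obtained for a stochastic model in \cite{BJ} and for particles coupled through a thermostat in \cite{Ca}. We know of no derivation of (\ref{V})-(\ref{S}) from Newton's equations, with or without a cutoff.

We give such a derivation on every time interval, in convex domains, for data that vanish near $\Gamma$ as in \cite{HV}. In the plane there is no cutoff. The argument follows the logarithm $L(t)$ of the ratio between the law of $Z(t)$ and $f(t)^{\otimes N}$, and stops the motion when $L$ reaches a level $A$. Until then every expectation can be computed with independent particles, at the price of a factor $e^A$. The derivative of $L$ is a sum over pairs whose kernel just fails to be square integrable. We subtract a time derivative, which replaces the kernel by its average over short free flights away from the wall. What remains has exponential tails, and these compensate for $e^A$. In three dimensions we do not remove the cutoff. There we compare trajectories through their bounces and recover the range of \cite{LP}.

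The paper is arranged as follows. Section 2 states the results. Section 3 studies reflected paths and constructs the planar limit solution. Section 4 introduces the stopped dynamics, and Section 5 collects estimates for independent particles. Close encounters are treated in Section 6. Section 7 bounds $L$ and completes the planar case. Section 8 deals with three dimensions.

\section{Notation and main results.}

\subsection{Reflected paths.}

Let $\delta(x)$ be the signed distance to $\partial\Omega$, positive in $\Omega$. It is smooth on a collar $\{|\delta|\le\delta_0\}$, where we extend $n$, and hence $v^*$, by $n=-\nabla\delta$.

A \emph{reflected path} with acceleration $a$ is a continuous curve $X$ in $\bar\Omega$ with finitely many bounces on each compact time interval. Between bounces it lies in $\Omega$ and $\ddot X=a$. At a bounce, $n\cdot\dot X\neq0$ and $\dot X(t+)=\dot X(t-)^*$. For $\eta\le\delta_0/2$, the path is \emph{$\eta$-transversal} if $|n\cdot\dot X|\ge\eta$ whenever $\delta(X)\le\eta$. Such a path leaves $\{\delta\le\eta\}$ between two bounces. Its number of bounces is therefore controlled by $\eta$, its speed and its duration.

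For $z=(x,v)$ and $z'=(x',v')$ we put
\[
\dist(z,z')=|x-x'|+\min\{|v-v'|,\ \delta(x')+|v-(v')^*|\},
\]
omitting the second entry if $x'$ is outside the collar. A H\"older or Lipschitz function satisfying (\ref{S}) has the same regularity with respect to $\dist$.

A solution of (\ref{N}) is \emph{regular} if the positions are distinct and each $X_i$ is a reflected path. Let $[0,\zeta)$ be the maximal interval of regular motion. We use Liouville's theorem in its usual form for billiards: on $\{\zeta>t\}$ the map $Z(0)\mapsto Z(t)$ is injective and preserves Lebesgue measure.

\subsection{Conditions on the initial data.}

We assume that
\begin{equation}
f_0\in C^2(\bar D)\text{ has compact support, satisfies (\ref{S}), and }\supp f_0\cap\Gamma=\emptyset.\label{data}
\end{equation}
In the plane we also assume that
\begin{equation}
\int_{\{f_0>0\}}|\nabla_{x,v}\log f_0|^{p_0}f_0\,dz<\infty\quad\text{for some }p_0>2.\label{fisher}
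\end{equation}
This holds, for instance, if $f_0$ is the cube of a nonnegative $C^1$ function with compact support.

\subsection{The mean-field theorems.}

Let $F_{N,k}(t)$ be the density of $(Z_1(t),\dots,Z_k(t))$. The constants $c,C>0$ may depend on $T$, the domain, the forces and the data. They never depend on $N\ge3$.

\begin{theorem}\label{T1}
Let $d=2$, let $\Omega$ be convex, and assume (\ref{data}), (\ref{fisher}). Then (\ref{V})-(\ref{S}) has a unique solution $f$ that is Lipschitz and compactly supported in $[0,T]\times\bar D$ for every $T$. Almost surely $\zeta=\infty$. For every $T$ there are $c,C$ such that, for $t\le T$,
\begin{align}
\PP(Z(t)\in B)&\le C\Big(\int_Bf(t)^{\otimes N}\Big)^c+CN^{-c}&&\text{for all Borel }B\subset D^N,\label{contig}\\
\|F_{N,k}(t)-f(t)^{\otimes k}\|_{L^1}&\le C(k/N)^c&&\text{for }1\le k\le N.\label{chaos}
\end{align}
\end{theorem}

\begin{remark}
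By (\ref{contig}), any property that holds with probability tending to one for independent samples of $f(t)$ does so for the charges at time $t$. For example, the empirical average of a function in $L^2(f(t))$ converges in probability at the rate $N^{-1/2}$.
\end{remark}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$.

\begin{theorem}\label{T2}
Let $d=3$, let $\Omega$ be convex, and assume (\ref{data}). Let $f$ be a Lipschitz, compactly supported solution of (\ref{V})-(\ref{S}) on $[0,T]$. In (\ref{N}) replace $K$ by $\chi(N^\beta|x-y|)K$, where $0<\beta<1/3$. Let $Y_i$ be the characteristic of $f$ that starts at $Z_i(0)$. For each $m$ there is $C$ such that, for large $N$ and with probability at least $1-N^{-m}$, we have $\zeta>T$ and
\[
\max_i\sup_{t\le T}\dist\big(Z_i(t),(Y_i(t),\dot Y_i(t))\big)\le\big(N^{-2\beta}+N^{-(1-\beta)/2}\big)e^{C\sqrt{\log N}}.
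\]
In particular the empirical measure converges weakly to $f(t)$ in probability.
\end{theorem}

Hwang and Vel\'azquez \cite[Theorem 1]{HV} proved that such a solution exists for every $T$ if $f_0$ satisfies (\ref{data}) and a first order compatibility condition at the wall. This includes every probability density in $C_c^2(\Omega\times\R^3)$.

Theorem \ref{T1} rests on the following result. It requires no convexity, no sign for the force, and no vanishing near $\Gamma$. Put $g=\nabla_v\log f$ on $\{f>0\}$ and $g=0$ elsewhere, and define
\[
L(t)=\sum_{i=1}^N\log\frac{f_0(Z_i(0))}{f(t,Z_i(t))}\in(-\infty,+\infty],\qquad t<\zeta.
\]

\begin{theorem}\label{T3}
Let $\Omega\subset\R^d$, $d\ge2$, be smooth and bounded. Let $E_0\in C^1(\bar\Omega)$, and let $K$ be any kernel that is $C^1$ off the diagonal of $\bar\Omega^2$, with
\begin{equation}
|K|\le C|x-y|^{-d/2},\qquad|\nabla_{x,y}K|\le C|x-y|^{-d/2-1}.\label{ker}
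\end{equation}
Let the probability densities $f(t)$ solve (\ref{V}), (\ref{S}), (\ref{field}). Suppose that $f$ is H\"older continuous on $[0,T]\times\bar D$, locally Lipschitz off $\Gamma$, and zero for $|v|\ge R$. Suppose also that, for some $\kappa\in(0,1)$ and $p_0>2$,
\begin{equation}
\sup_{t\le T}\Big(\|f(t)\|_{L^2_xH^{1+\kappa}_v}+\|g(t)\|_{L^{p_0}(f(t))}\Big)<\infty.\label{reg}
\end{equation}
Then there are $c,C$ such that, for all $A\ge1$,
\begin{equation}
\PP\Big(\zeta>T\text{ and }\sup_{t\le T}L(t)<A\Big)\ge1-C(e^{-cA}+N^{-c}).\label{tight}
\end{equation}
\end{theorem}

\section{The limit problem.}

\subsection{Characteristics stay away from the grazing set.}

The following velocity lemma is that of \cite{HV}, which goes back to \cite{Guo}, \cite{Hw}. We include the short proof.

\begin{lemma}\label{vel}
Let $\Omega$ be convex and assume (\ref{data}). Let $E$ be continuous, with $\|E(t)\|_{C^{1/2}(\bar\Omega)}\le M$ and $n\cdot E=h$ on $\partial\Omega$. Then the characteristics starting in $\supp f_0$ exist on $[0,T]$ and are $\eta$-transversal, where $\eta>0$ depends on $E$ only through $M$.
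\end{lemma}

\begin{proof}
The speeds are bounded. In the collar let $\bar x$ be the nearest point of $\partial\Omega$, and set $H=h(\bar x)-\nabla^2\delta(x)[v,v]$. Since $\delta$ is concave, $H\ge\min h>0$. Along a characteristic, $\ddot\delta=-H+O(\delta^{1/2})$. Hence $\alpha=\frac12\dot\delta^2+\delta H$, which is continuous at bounces, satisfies
\[
|\dot\alpha|=|\dot\delta(\ddot\delta+H)+\delta\dot H|\le C(|\dot\delta|\delta^{1/2}+\delta)\le C\alpha.
\]
The same inequality holds for $\min(\alpha,\delta_0\min h)$, extended by a constant outside the collar. This function has a positive lower bound on $\supp f_0$, and so it has one up to time $T$. This gives transversality, which in turn allows the path to be continued.
\end{proof}

\subsection{Comparison of two reflected paths.}

\begin{lemma}\label{comp}
Given $M,T,\eta$, there are $c,C$ with the following property. Let $Y$ be an $\eta$-transversal reflected path on $[0,T]$ with acceleration $a$. Let $X$ be a reflected path on $[0,t]\subset[0,T]$ with acceleration $b$. Assume $|\dot Y|,|a|,|b|\le M$ and
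\[
\vartheta(t):=|(X,\dot X)(0)-(Y,\dot Y)(0)|+\int_0^t|a-b|\,ds\le c.
\]
Then $X$ is $\eta/2$-transversal on $[0,t]$, and at time $t$
\begin{equation}
\dist((X,\dot X),(Y,\dot Y))\le C\vartheta(t),\qquad|X-Y|\le C\vartheta(0)+C\int_0^t\vartheta(s)\,ds.\label{stab}
\end{equation}
If also $\delta(Y(t))>C\vartheta(t)$, the two paths have the same number of bounces in $[0,t]$. The times, positions and velocities of corresponding bounces then differ by at most $C\vartheta(t)$.
\end{lemma}

\begin{proof}
The mirror map $\iota(x)=x+2\delta(x)n(x)$ is a smooth involution of the collar, and $\nabla\iota\,v=v^*$ on $\partial\Omega$. For a path in the collar with $n\cdot\dot X\ne0$, put $\hat X=X$ when $n\cdot\dot X>0$ and $\hat X=\iota(X)$ when $n\cdot\dot X<0$. The unfolded path $\hat X$ is $C^1$ and crosses the wall when $X$ bounces. Its acceleration is $b$ before the crossing and $\nabla\iota\,b+\nabla^2\iota[\dot X,\dot X]$ after it.

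Divide $[0,T]$ into a bounded number of intervals $[t_j,t_{j+1}]$ of length at most $\eta/(4M)$. If $\delta(Y(t_j))\ge\eta/2$, put $\xi=X-Y$ on this interval. Otherwise put $\xi=\hat X-\hat Y$. We argue as long as $|\xi|+|\dot\xi|$ is below a small constant.

On an interval of the first kind neither path bounces, and $\ddot\xi=b-a$. On an interval of the second kind, $\delta(\hat Y)$ decreases at rate at least $\eta$, and hence $\delta(\hat X)$ decreases at rate at least $\eta/2$. In both cases $X$ is $\eta/2$-transversal. When $\hat X$ and $\hat Y$ are on the same side of the wall,
\[
|\ddot\xi|\le C(|a-b|+|\xi|+|\dot\xi|).
\]
When they are on opposite sides, $|\ddot\xi|\le C$ and $|\delta(\hat Y)|\le|\xi|$. The time spent on opposite sides during $[t_j,s]$ is therefore at most
\[
\frac2\eta\sup_{[t_j,s]}|\xi|\le C|\xi(t_j)|+C\int_{t_j}^s|\dot\xi|.
\]
On either kind of interval, Gronwall's inequality now gives
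\[
(|\xi|+|\dot\xi|)(s)\le C(|\xi|+|\dot\xi|)(t_j)+C\int_{t_j}^s|a-b|.
\]

Whenever we pass to or from the unfolded paths, including at time zero, $n\cdot\dot X$ and $n\cdot\dot Y$ have the same sign. Thus $|\xi|$ and $|\xi|+|\dot\xi|$ each change by a bounded factor. It follows that $|\xi|+|\dot\xi|\le C\vartheta$, which justifies the smallness assumption if $c$ is small. Integrating $\dot\xi$ gives $|\xi(t)|\le C\vartheta(0)+C\int_0^t\vartheta$. Folding the paths back yields (\ref{stab}). The last assertion follows from the bound on the time spent on opposite sides.
\end{proof}

We shall combine (\ref{stab}) with the elementary implication
\begin{equation}
u(t)\le\eps+\Lambda\int_0^t(t-s)u(s)\,ds\ \text{ for all }t\quad\Longrightarrow\quad u(t)\le\eps e^{t\sqrt\Lambda}.\label{gron}
\end{equation}

\subsection{Global solutions in the plane.}

\begin{proposition}\label{exist}
Under the assumptions of Theorem \ref{T1}, for every $T$ there is a unique Lipschitz, compactly supported solution on $[0,T]$. It satisfies (\ref{reg}) for every $\kappa<1/2$.
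\end{proposition}

\begin{proof}
\emph{Existence.} Let $Q(t)=Q_0e^{C_1t}$, where $Q_0\ge1$ bounds the initial speeds. Consider the functions $\rho$ on $[0,T]\times\bar\Omega$ with
\[
\int\rho(t)\,dx=1,\qquad0\le\rho(t)\le\pi\|f_0\|_\infty Q(t)^2,\qquad\|\rho\|_{C^{1/2}_{t,x}}\le C_2.
\]
For large $C_2$ they form a nonempty convex set, which is compact in the uniform norm. The fields (\ref{field}) are $C^{1,1/2}$ in $x$ by the Schauder estimates. By (\ref{green}), with constants independent of $C_2$,
\begin{gather*}
|E|\le C(1+\|\rho(t)\|_\infty^{1/2})\le C_1Q(t),\\
|E(t,x)-E(t,y)|\le C\log(1/\eps)\,(|x-y|+\eps),\qquad0<\eps\le\tfrac12.
\end{gather*}
The first line fixes $C_1$. Characteristics starting in $\supp f_0$ thus have speed at most $Q(t)$, and they are uniformly transversal by Lemma \ref{vel}. They transport $f_0$ to a function $f$ satisfying (\ref{S}). Its density $\tilde\rho$ satisfies the first two conditions above.

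Follow the backward characteristic from $z\in\supp f(t)$. Compare it with one that starts within $\eps$ of $z$, in a field within $\eps$ of $E$. For small $\eps$, Lemma \ref{comp} and (\ref{gron}) with $\Lambda=C\log(1/\eps)$ show that the second path exists down to time zero, and that the two stay within $C\eps^{1/2}$ in the sense of $\dist$. Hence $f(t)$ is $\frac12$-H\"older and depends continuously on $\rho$ in the uniform norm. Since $f$ is constant along characteristics, it is also $\frac12$-H\"older in $t$. These bounds do not involve $C_2$. For large $C_2$, Schauder's theorem therefore gives a fixed point of $\rho\mapsto\tilde\rho$.

At the fixed point $E$ is Lipschitz in $x$. The same comparison with $\Lambda=C$ shows that $f$ is Lipschitz. It follows that $E$ is also Lipschitz in $t$.

\emph{Uniqueness.} For two such solutions the boundary flux of $|f-\tilde f|$ vanishes by (\ref{S}), and
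\[
\frac d{dt}\|f-\tilde f\|_{L^1}\le C\|E-\tilde E\|_{L^1}\le C\|f-\tilde f\|_{L^1}.
\]

\emph{The bounds (\ref{reg}).} Let $\Psi$ be the flow from time $t$ back to time zero. It is $C^1$ near almost every $z\in\supp f(t)$. Its Jacobian matrix is a product of a bounded number of factors. Each flight contributes the fundamental matrix of the variational equation, whose coefficient is $\nabla_xE$. Each bounce contributes a matrix that depends smoothly on the position, velocity and field at the bounce, as long as $n\cdot v\ne0$. Thus $|\nabla f(t)|\le C|\nabla f_0|\circ\Psi$, and the bound on $g$ follows from (\ref{fisher}) and Liouville's theorem.

Now let $z'=z+(0,w)$ with $|w|$ small. Suppose that the position of $\Psi(z)$ is farther than $C|w|$ from the wall. By the last part of Lemma \ref{comp} and the regularity of $E$, corresponding factors at $z$ and $z'$ differ by $O(|w|^{1/2})$. So $|\nabla f(t,z')-\nabla f(t,z)|\le C|w|^{1/2}$. The excluded points form a set of measure $O(|w|)$, and $\nabla f$ is bounded. The case $z'\in\supp f(t)$ is symmetric. We obtain
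\[
\|\nabla f(t,\cdot+(0,w))-\nabla f(t)\|_{L^2(D)}\le C|w|^{1/2},
\]
which gives (\ref{reg}).
\end{proof}

\section{The particle dynamics is regular as long as $L$ is bounded.}

From here until the end of the proof of Theorem \ref{T3} we work under its assumptions. The next lemma is an almost everywhere substitute for Lemma \ref{vel}, in the spirit of \cite{MPPP}.

\begin{lemma}\label{null}
The initial configurations for which $\zeta<\infty$ and the speeds are bounded on $[0,\zeta)$ form a Lebesgue null set.
\end{lemma}

\begin{proof}
It suffices to consider the set where $\zeta\le M$ and all speeds are at most $M$. The function
\[
\Theta=\sum_{i\ne j}|x_i-x_j|^{-1}+\sum_i\delta(x_i)^{-1/2}
\]
is integrable on $\Omega^N$. By Liouville's theorem, $\int_0^\zeta\Theta(Z(t))\,dt<\infty$ almost everywhere on our set. For such a motion $\log|X_i-X_j|$ has an integrable derivative. So the mutual distances are bounded below and the accelerations are bounded.

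In the collar, $\alpha_i=\delta(X_i)+(n\cdot V_i)^2$ is continuous at bounces and satisfies
\[
|\dot\alpha_i|\le C'|n\cdot V_i|\le C'\alpha_i\,\delta(X_i)^{-1/2},
\]
where $C'$ depends on the motion. Applying Gronwall's inequality to $\min(\alpha_i,\delta_0)$, we find that every $X_i$ is $\eta$-transversal on $[0,\zeta)$ for some $\eta>0$. The motion then extends regularly past $\zeta$, a contradiction.
\end{proof}

By (\ref{S}), $L$ is continuous with values in $(-\infty,+\infty]$, and $L(0)=0$. Let $\tau_A$ be the first time in $[0,T]\cap[0,\zeta)$ at which $L=A$, with $\tau_A=\infty$ if there is none. While $L<\infty$ all speeds are less than $R$. Hence $\min(\tau_A,T)<\zeta$ almost surely, and we may restrict all velocities to $|v|\le R$.

Write $\EE_t$ and $\PP_t$ for expectation and probability under $f(t)^{\otimes N}$. Since $f_0^{\otimes N}(Z(0))=e^{L(t)}f(t)^{\otimes N}(Z(t))$, Liouville's theorem gives
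\begin{equation}
\EE\big[\mathbf 1_{\{t<\tau_A\}}\Xi(Z(t))\big]\le e^A\,\EE_t\Xi\qquad\text{for all }\Xi\ge0,\ t\le T.\label{dom}
\end{equation}

From now on $\|\cdot\|_q$ is the $L^q$ norm for the appropriate tensor power of $f(t)$. All estimates are uniform in $t\le T$. For a kernel $\omega(z_1,\dots,z_m)$, let $P_j\omega$ be its mean in $z_j$, and let $\Pi=\prod_j(1-P_j)$. We call $\omega$ \emph{canonical} if $\Pi\omega=\omega$. For $m=2$ we set
\[
\U(\omega)=\frac1{N-1}\sum_{i\ne j}\omega(z_i,z_j).
\]

Put $\tilde K(x,y)=K(x,y)-\int K(x,y')\rho(t,y')\,dy'$. Then
\begin{equation}
\dot V_i=E(t,X_i)+\frac1{N-1}\sum_{j\ne i}\tilde K(X_i,X_j).\label{fluct}
\end{equation}
Along a regular motion $f(t,Z_i(t))$ is locally Lipschitz in $t$. By the theorems of Liouville and Fubini, almost surely the chain rule and (\ref{V}) apply at almost every time. Since $\int gf\,dv=0$, we obtain, as long as $L$ is finite,
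\begin{equation}
\dot L=\U(\Pi S),\qquad S(t,z,z')=-K(x,x')\cdot g(t,z).\label{Ldot}
\end{equation}
This is the pathwise form of the relative entropy identity of \cite{JW}.

\section{Estimates for independent particles.}

\begin{lemma}\label{Lq}
If $\omega$ is a canonical kernel in $m\le3$ variables and $1\le q\le2$, then
\[
\Big\|\sum_{i_1,\dots,i_m\ \mathrm{distinct}}\omega(z_{i_1},\dots,z_{i_m})\Big\|_q\le CN^{m/q}\|\omega\|_q.
\]
\end{lemma}

\begin{proof}
Consider the linear map $\omega\mapsto\sum\Pi\omega(z_{i_1},\dots,z_{i_m})$ on all kernels. For $q=1$ the bound is the triangle inequality. For $q=2$ it holds because terms with different sets of indices are orthogonal. The Riesz-Thorin theorem gives the remaining cases.
\end{proof}

The proof of the next lemma counts indices as in \cite{JW}.

\begin{lemma}\label{tail}
Let $p>2$. There are $c,C$, depending only on $p$, such that every canonical $\omega(z,z')$ with $\|\omega\|_p\le1$ satisfies
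\[
\EE_t(|\U(\omega)|-\lambda)_+\le C(e^{-c\lambda}+N^{-c}),\qquad\lambda\ge0.
\]
\end{lemma}

\begin{proof}
Let $M=N^{1/12}$ and $\omega_1=\Pi(\omega\mathbf 1_{|\omega|\le M})$. Then $|\omega_1|\le4M$, $\|\omega_1\|_2\le1$ and $\|\omega-\omega_1\|_2\le M^{1-p/2}$. By Lemma \ref{Lq} it suffices to treat $\omega_1$.

Expand $\EE_t\,\U(\omega_1)^m$ for even $m$. A term vanishes unless each of its indices occurs at least twice. Consider a remaining term, with $k\le m$ distinct indices. Their multiplicities exceed two by a total of $2(m-k)$. So at most $6(m-k)$ factors contain an index of multiplicity three or more, and we bound each of these by $4M$. In the product of the other factors each variable occurs at most twice. The integral of such a product is at most the product of the $L^2$ norms, by Finner's inequality \cite{Fi}.

The number of terms with $k$ distinct indices is at most $\binom Nkk^{2m}\le(eN)^km^{2m-k}$. Therefore, for $m\le\sqrt N$,
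\[
\EE_t\,\U(\omega_1)^m\le(2em)^m\sum_{k\le m}\Big(\frac{m(4M)^6}{eN}\Big)^{m-k}\le(Cm)^m.
\]
For large $\lambda$ and $N$ we use $(|u|-\lambda)_+\le\lambda^{1-m}u^m$ with $m$ close to $\min(c\lambda,\sqrt N)$. In the other cases the second moment suffices.
\end{proof}

\section{A corrector for close encounters.}

\subsection{Approximation of $g$.}

\begin{lemma}\label{approx}
There is $\kappa_1>0$ such that for each $\ell\in(0,1]$ there is a $C^1$ field $\gamma(t,z)$, vanishing for $\delta(x)\le\ell$, with
\[
|\gamma|+|\nabla_{t,x,v}\gamma|\le C/\ell,\qquad\|g-\gamma\|_2\le C\ell^{\kappa_1}.
\]
\end{lemma}

\begin{proof}
Let $f^\eps$ be the mollification of $f$ in $v$ at scale $\eps$. Put $\lambda=\eps^\kappa$, $\theta=\frac12-\frac1{p_0}$ and $\gamma_0=\nabla_vf^\eps/(f+\lambda)$. On $\{f>0\}$,
\[
g-\gamma_0=\frac{\lambda g}{f+\lambda}+\frac{\nabla_v(f-f^\eps)}{f+\lambda}.
\]
Since $\int f\lambda/(f+\lambda)\,dz\le C\lambda$, H\"older's inequality bounds the norm of the first term by $C\lambda^\theta$. By (\ref{reg}), the norm of the second is at most $C\lambda^{-1/2}\eps^\kappa=C\lambda^{1/2}$.

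The H\"older norm of $\gamma_0$ is bounded by a power of $1/\eps$. We extend and mollify $\gamma_0$, with uniform error at most $\eps$. We then multiply by a cutoff that vanishes for $\delta\le\eps$ and equals one for $\delta\ge2\eps$. The last step adds the error $\|g\mathbf 1_{\delta\le2\eps}\|_2\le C\eps^\theta$. The resulting field has $C^1$ norm at most $C\eps^{-m}$ for a fixed $m\ge1$. Take $\eps=\ell^{1/m}$.
\end{proof}

\subsection{Averaging along free flights.}

For dyadic $r$ define
\[
K_r=\big[\chi(|x-x'|/r)-\chi(|x-x'|/2r)\big]K,\qquad S_r=-K_r(x,x')\cdot g(t,z).
\]
The kernel $K_r$ is supported in $|x-x'|\le2r$, and $|K_r|+r|\nabla K_r|\le Cr^{-d/2}$. Thus $\|S_r\|_2\le C$, with no decay as $r\to0$. We gain a power of $r$ from the transport operator
\[
\D=\partial_t+v\cdot\nabla_x+E(t,x)\cdot\nabla_v+v'\cdot\nabla_{x'}+E(t,x')\cdot\nabla_{v'}.
\]
Transport is also the source of the gain in \cite{DJ} and \cite{NN}, where it acts on a dual hierarchy.

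\begin{lemma}\label{corr}
There are $p\in(2,p_0]$ and $a>0$ with the following property. For all small $r$ there is a $C^1$ kernel $\psi_r(t,z,z')$, vanishing when $x$ or $x'$ is near $\partial\Omega$, such that
\[
\|\psi_r\|_p+\|\nabla_{v,v'}\psi_r\|_p+\|S_r-\D\psi_r\|_p\le Cr^a.
\]
\end{lemma}

\begin{proof}
Let $\sigma=r^{2/3}$ and $\ell=r^{1/12}$, and take $\gamma$ from Lemma \ref{approx}. Extend $K_r$ by zero in its second variable. For $\delta(x)>\ell/2$ put
\begin{align*}
I&=\int_0^\sigma\Big(1-\frac s\sigma\Big)K_r(x+sv,x'+sv')\,ds,\\
J&=\frac1\sigma\int_0^\sigma K_r(x+sv,x'+sv')\,ds,
\end{align*}
and let $\psi_r=\gamma(t,z)\cdot I$. On its support, $\delta(x)\ge\ell$ and $|x-x'|\le2r+2R\sigma\ll\ell$. So both flights stay away from the wall, and $\psi_r$ is $C^1$. An integration by parts in $s$ gives $(v\cdot\nabla_x+v'\cdot\nabla_{x'})I=J-K_r$. Hence
\[
S_r-\D\psi_r=-K_r\cdot(g-\gamma)-\gamma\cdot J-(\D\gamma)\cdot I-\gamma\cdot\big(E(x)\cdot\nabla_v+E(x')\cdot\nabla_{v'}\big)I.
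\]

Both $E$ and $f$ are bounded, and $f$ has bounded support. We integrate first in $x'$. Minkowski's inequality gives, on $\{\delta(x)\ge\ell\}$,
\[
\|K_r\cdot(g-\gamma)\|_2\le C\ell^{\kappa_1},\qquad\|I\|_2\le C\sigma,\qquad\|\nabla_{v,v'}I\|_2\le C\sigma^2/r=Cr^{1/3}.
\]
The two flights are within distance $2r$ for a time at most $4r/|v-v'|$. Therefore
\[
|J|\le\frac{Cr^{1-d/2}}{\sigma|v-v'|},\qquad\int|J|\,dx'\le Cr^{d/2}.
\]
Since $|v-v'|^{-1}$ is locally integrable, $\|J\|_2\le C(r/\sigma)^{1/2}=Cr^{1/6}$.

The field $\gamma$ and its derivatives cost a factor $r^{-1/12}$. So the $L^2$ norms of the three functions in the statement are $O(r^{\min(\kappa_1,1)/12})$. Their $L^{p_0}$ norms are bounded by a fixed power of $1/r$. Interpolation gives the result for $p$ close to $2$.
\end{proof}

\subsection{The corrector along the particle dynamics.}

Set $W_r=\U(\Pi\psi_r)$. This function does not depend on $z_i$ when $x_i$ is near the wall, so it does not jump at bounces. We regard its derivative $\dot W_r$ along (\ref{N}) as a function of $(t,Z)$.

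\begin{lemma}\label{decomp}
There is $q_1\in(1,2)$ such that, for all small $r$,
\[
\U(\Pi S_r)=\dot W_r+\U(\omega_r)+c_r(t)+e_r(t,Z),
\]
where $\omega_r$ is canonical and
\[
\|\omega_r\|_p+|c_r|\le Cr^a,\qquad\|e_r\|_{q_1}\le Cr^aN^{-c},\qquad\|\dot W_r\|_{q_1}\le C.
\]
\end{lemma}

\begin{proof}
Since $\psi_r$ vanishes near the wall, (\ref{V}) implies $\D\Pi\psi_r=\Pi\D\psi_r$. By (\ref{fluct}),
\begin{equation}
\dot W_r=\U(\Pi\D\psi_r)+\frac1{(N-1)^2}\sum_i\sum_{j\ne i}\sum_{l\ne i}\tilde K(x_i,x_l)\cdot b(z_i,z_j),\label{triple}
\end{equation}
where $b(z,z')=\nabla_v[\Pi\psi_r(z,z')+\Pi\psi_r(z',z)]$. The kernel $b$ has mean zero in $z'$, and $\|b\|_p\le Cr^a$.

Choose $q\in(\frac32,2)$ so that $\frac1{q_1}:=\frac1q+\frac1p<1$. By (\ref{ker}),
\begin{equation}
\sup_x\|\tilde K(x,\cdot)\|_q+\sup_y\|\tilde K(\cdot,y)\|_q\le C.\label{rows}
\end{equation}

In the terms of (\ref{triple}) with $j=l$, the kernel $\tilde K\cdot b$ has $L^{q_1}$ norm $O(r^a)$. Split it into its mean and canonical kernels in one and two variables. By Lemma \ref{Lq}, these terms equal a constant of size $O(r^a)$ plus an error of size $O(r^aN^{1/q_1-1})$ in $L^{q_1}$.

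In the terms with $j\ne l$, the kernel $\Phi(z,z',z'')=\tilde K(x,x'')\cdot b(z,z')$ has mean zero in $z'$ and in $z''$. By (\ref{rows}), $\|\Phi\|_q\le Cr^a$. The part $\Phi-P_1\Phi$ is canonical in three variables. It contributes $O(r^aN^{3/q-2})$ in $L^q$, and $3/q<2$. The part $P_1\Phi$ is canonical in two variables and contributes $\frac{N-2}{N-1}\U(P_1\Phi)$. By (\ref{rows}) and Schur's test, the integral operator with kernel $\tilde K$ and its transpose are bounded on $L^p(\rho)$. Hence $\|P_1\Phi\|_p\le C\|b\|_p$.

This proves the decomposition with
\[
\omega_r=\Pi(S_r-\D\psi_r)-\tfrac{N-2}{N-1}P_1\Phi.
\]
The bound on $\dot W_r$ follows from it, because $\|\U(\Pi S_r)\|_2\le C\|S_r\|_2\le C$.
\end{proof}

\section{The stopping argument: global bound for $L(t)$.}

\begin{proposition}\label{step}
There are $\Delta,c,C>0$, independent of $A$, with the following property. For large $N$ and every $A\ge1$ there is a function $\Xi_A(t,Z)\ge0$ with
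\[
\EE_t\Xi_A\le C(e^{-3A}+N^{-c})
\]
such that, almost surely,
\[
L(t)-L(t_0)\le\frac A2+\int_{t_0}^t\Xi_A(s,Z(s))\,ds
\]
whenever $0\le t_0\le t\le\min(t_0+\Delta,\tau_{2A},T)$.
\end{proposition}

\begin{proof}
Let $\lambda\ge1$. We have $\|\Pi\psi_r\|_p\le Cr^a$, so Lemma \ref{tail} and Markov's inequality give
\[
\PP_t(|W_r|>\lambda r^{a/2})\le\frac{2}{\lambda r^{a/2}}\,\EE_t\big(|W_r|-\tfrac12\lambda r^{a/2}\big)_+\le Cr^{a/2}(e^{-c\lambda}+N^{-c}).
\]
By H\"older's inequality and Lemma \ref{decomp}, summing over all small dyadic $r$,
\begin{equation}
\sum_r\EE_t\big[|\dot W_r|\mathbf 1_{\{|W_r|>\lambda r^{a/2}\}}\big]\le C(e^{-c_1\lambda}+N^{-c_1})\label{exc}
\end{equation}
for some $c_1\in(0,1)$. Take $\lambda=3A/c_1$. Then fix a small dyadic $r_0$, independent of $A$ and $N$, such that
\begin{equation}
2\lambda\sum_{r\le r_0}r^{a/2}\le A/4.\label{r0}
\end{equation}

In the rest of the proof sums run over $N^{-2}\le r\le r_0$. Write $S=S_{\rm far}+\sum S_r+S_{\rm near}$, where $S_{\rm far}=\chi(|x-x'|/2r_0)S$. Then $\|S_{\rm far}\|_p\le C$. The kernel $S_{\rm near}$ is supported in $|x-x'|\le2N^{-2}$, so $\|S_{\rm near}\|_1\le CN^{-2}$ and $\|\U(\Pi S_{\rm near})\|_1\le C/N$. By (\ref{Ldot}) and Lemma \ref{decomp},
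\begin{equation}
\dot L\le\sum\dot W_r+\U(\omega)+C+e,\label{Lsplit}
\end{equation}
where $\omega$ is canonical, $\|\omega\|_p\le C$ and $\|e\|_1\le CN^{-c}$. Define
\[
\Xi_A=(|\U(\omega)|-C_3A)_++|e|+\sum|\dot W_r|\mathbf 1_{\{|W_r|>\lambda r^{a/2}\}}.
\]
If $C_3$ is large, Lemma \ref{tail} and (\ref{exc}) give the required bound on $\EE_t\Xi_A$.

Along the motion, $\dot W_r\mathbf 1_{\{|W_r|\le\lambda r^{a/2}\}}$ is the derivative of $W_r$ truncated at $\pm\lambda r^{a/2}$. Its integral over any time interval is thus at most $2\lambda r^{a/2}$. Integrating (\ref{Lsplit}) and using (\ref{r0}), we get
\[
L(t)-L(t_0)\le\frac A4+(C_3A+C)\Delta+\int_{t_0}^t\Xi_A\,ds.
\]
It remains to choose $\Delta=1/(4C_3+4C)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
We may assume that $N$ is large. Let $t_1=\min(t_0+\Delta,T)$. If $\tau_A>t_0$ and $\tau_{2A}\le t_1$, then $L$ increases by at least $A$ on $[t_0,\tau_{2A}]$. By Proposition \ref{step}, the integral of $\Xi_A$ over that interval is at least $1/2$. Markov's inequality and (\ref{dom}) give
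\begin{align*}
\PP(\tau_{2A}\le t_1)&\le\PP(\tau_A\le t_0)+2e^{2A}\int_{t_0}^{t_1}\EE_s\Xi_A\,ds\\
&\le\PP(\tau_A\le t_0)+C(e^{-A}+e^{2A}N^{-c}).
\end{align*}
We start at $t_0=0$ and apply this $m=\lceil T/\Delta\rceil$ times, doubling the level each time. For $A\ge2^m$ the result is
\[
\PP(\tau_A\le T)\le C\big(e^{-2^{-m}A}+e^AN^{-c}\big).
\]
Since $\min(\tau_A,T)<\zeta$ almost surely, this proves (\ref{tight}) for $2^m\le A\le\frac c2\log N$. Larger values of $A$ follow by monotonicity, and smaller ones by enlarging $C$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Proposition \ref{exist} provides $f$. Regular motions conserve the energy
\[
\sum_i\Big(\frac{|V_i|^2}2-\phi_0(X_i)\Big)-\frac1{N-1}\sum_{i<j}G(X_i,X_j).
\]
As $G$ is bounded above, the speeds stay bounded. By Lemma \ref{null}, $\zeta=\infty$ almost surely.

For $d=2$ the bounds (\ref{green}) and (\ref{ker}) coincide, so Theorem \ref{T3} applies. Let $\mu=\int_Bf(t)^{\otimes N}$. By (\ref{dom}) and (\ref{tight}),
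\[
\PP(Z(t)\in B)\le e^A\mu+C(e^{-cA}+N^{-c}).
\]
We obtain (\ref{contig}) by taking $A=1+\frac12\log(1/\mu)$, or letting $A\to\infty$ if $\mu=0$.

For (\ref{chaos}), take $A=1+\log(N/k)$. Then $\PP(\tau_A\le T)\le C(k/N)^c$, and we may assume that this is at most $1/2$. Conditioned on $\tau_A>T$, the law of $Z(t)$ is symmetric and bounded by $2e^Af(t)^{\otimes N}$. Its entropy relative to $f(t)^{\otimes N}$ is therefore at most $A+1$. By superadditivity over $\lfloor N/k\rfloor$ disjoint blocks, its $k$-particle marginal has relative entropy at most $2k(A+1)/N$. Pinsker's inequality yields
\[
\|F_{N,k}(t)-f(t)^{\otimes k}\|_{L^1}\le2\PP(\tau_A\le T)+2\sqrt{k(A+1)/N},
\]
which implies (\ref{chaos}).
\end{proof}

\section{The three-dimensional case.}

We follow the trajectory method of \cite{LP}, with Lemma \ref{comp} in place of the stability estimate in free space.

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
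The density $\rho$ is Lipschitz, so $E$ is $C^{1,1/2}$ in $x$. By Lemma \ref{vel} the paths $Y_i$ are $\eta$-transversal. They are independent, and $Y_i(t)$ has density $\rho(t)$.

Put $\eps=N^{-\beta}$, $K^\eps=\chi(|x-y|/\eps)K$ and $w(x,y)=(\eps+|x-y|)^{-3}$. By (\ref{green}) and convexity, if $|\tilde x-x|,|\tilde y-y|\le\eps/4$ then
\begin{equation}
|K^\eps(\tilde x,\tilde y)-K^\eps(x,y)|\le Cw(x,y)(|\tilde x-x|+|\tilde y-y|).\label{lip}
\end{equation}

\emph{Sampling error.} Given $Y_i(t)$, the variables $K^\eps(Y_i,Y_j)$, $j\ne i$, are independent. They are $O(\eps^{-2})$ and have second moment $O(\eps^{-1})$. The variables $w(Y_i,Y_j)$ are $O(\eps^{-3})$, with mean $O(\log N)$ and second moment $O(\eps^{-3})$. Since $N\eps^3\ge1$, Bernstein's inequality gives
\begin{gather}
\Big|\frac1{N-1}\sum_{j\ne i}K^\eps(Y_i,Y_j)-\int K^\eps(Y_i,y)\rho(t,y)\,dy\Big|\le\frac{C\log N}{\sqrt{N\eps}},\label{b1}\\
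\frac1{N-1}\sum_{j\ne i}w(Y_i,Y_j)\le C\log N,\label{b2}
\end{gather}
outside an event whose probability is any prescribed negative power of $N$. The left sides are Lipschitz in $t$, with constants polynomial in $N$. A union bound over a time grid makes (\ref{b1}), (\ref{b2}) valid for all $i$ and $t\le T$ with probability at least $1-N^{-m}$. We work on this event.

\emph{Cutoff error.} The field $E^\eps(t,x)=\int(K-K^\eps)(x,y)\rho(t,y)\,dy$ is $O(\eps)$ everywhere. The function $K(x,y)-(x-y)/(4\pi|x-y|^3)$ is harmonic in $y$. By (\ref{green}) and the maximum principle, it is $O(\delta(x)^{-2})$ for $|y-x|\le\delta(x)$. The free kernel is odd and $\rho$ is Lipschitz, so
\[
|E^\eps(t,x)|\le C(\eps^2+\eps^3\delta(x)^{-2})\qquad\text{if }\delta(x)>\eps.
\]
A transversal path spends a time $O(\lambda)$ in $\{\delta\le\lambda\}$. Hence $\int_0^T|E^\eps(t,Y_i)|\,dt\le C\eps^2$.

\emph{Comparison.} Let $u=\max_i|X_i-Y_i|$. As long as the motion is regular and $u\le\eps/4$, (\ref{lip})-(\ref{b2}) show that the accelerations of $X_i$ and $Y_i$ differ by at most
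\[
Cu\log N+C(N\eps)^{-1/2}\log N+|E^\eps(t,Y_i)|=o(1).
\]
Lemma \ref{comp} therefore applies to each pair $X_i,Y_i$, with
\[
\vartheta_i(t)\le e_N+C\log N\int_0^tu\,ds,\qquad e_N=C\eps^2+C(N\eps)^{-1/2}\log N.
\]
By (\ref{stab}), $u(t)\le Ce_N+C\log N\int_0^t(t-s)u(s)\,ds$. Then (\ref{gron}) gives $u\le Ce_Ne^{C\sqrt{\log N}}$. This is $o(\eps)$ because $0<\beta<1/3$, so $u$ never reaches $\eps/4$.

The cutoff force is smooth and bounded, so Lemma \ref{null} gives $\zeta=\infty$ almost surely. The first estimate in (\ref{stab}) now yields the asserted bound. Since $f(t)$ gives no mass to the wall, convergence of the empirical measure follows from the law of large numbers for the $(Y_i,\dot Y_i)$.
\end{proof}

\end{document}
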